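\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\QI}{QI}

\begin{document}

\title{Quasi-isometric rigidity of Kac--Moody lattices with word hyperbolic Weyl group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quasi-isometry of a Kac--Moody lattice of irreducible indefinite type is at finite distance from a commensuration, provided that the Weyl group is word hyperbolic and the ground field has at least four elements. This covers all indefinite types of rank two or three. In every rank it covers the generic Cartan matrices, whose buildings are quasi-isometric to trees. No rigidity of the buildings themselves is used.
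\end{abstract}
\maketitle

\section{Introduction}

A non-uniform irreducible lattice in a semisimple group is usually determined by its word metric in a very strong sense: each of its quasi-isometries is at finite distance from an isomorphism between subgroups of finite index. Schwartz \cite{Sch} discovered this in rank one. It was proved in higher rank by Eskin \cite{Esk} (see also \cite{Dru}), and for various $S$-arithmetic groups by Taback \cite{Tab} and Wortman \cite{Wor}.

Kac--Moody groups over finite fields provide non-uniform lattices outside the linear world. Let $A=(a_{st})_{s,t\in S}$ be a generalized Cartan matrix with Weyl group $(W,S)$, and let $\Gamma(A,q)$ be the simply connected Kac--Moody group of type $A$ over $\F_q$ \cite{Tits}, divided by its center. It acts on a pair of buildings $X_\pm$. It is a lattice in $\Aut(X_+)\times\Aut(X_-)$ when
\begin{equation}\label{Lattice}\tag{$\dagger$}
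 \sum_{w\in W}q^{-\ell(w)}<\infty,
\end{equation}
for instance when $q\geq |S|$; see \cite{Rem}, \cite{CG}. Caprace and R\'emy proved that these lattices are typically simple \cite{CR1}. They also showed that the lattices are undistorted in $X_+\times X_-$ and fall into infinitely many quasi-isometry classes \cite{CR2}. This leaves the problem of determining their quasi-isometries, and the groups quasi-isometric to them.

The arithmetic arguments do not carry over. Some of the buildings involved are known to be rigid, notably the Fuchsian ones \cite{BP}, \cite{Xie}. Others are quasi-isometric to trees and have no rigidity at all. Moreover, there is no ambient algebraic group in which to recognize a commensuration. Our main result is the following.

\begin{mainthm}
Let $\Gamma=\Gamma(A,q)$, where $A$ is indecomposable of indefinite type, $W$ is word hyperbolic, $q\geq4$, and \eqref{Lattice} holds. Let $\Gamma'$ be another such group.
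\begin{enumerate}
\item Every quasi-isometry $\Gamma\to\Gamma'$ is at finite distance from an isomorphism between subgroups of finite index. In particular, $\QI(\Gamma)$ is the abstract commensurator of $\Gamma$.
\item Every finitely generated group quasi-isometric to $\Gamma$ is, modulo a finite normal subgroup, commensurable with $\Gamma$.
\item If both groups have rank at least three, they are quasi-isometric only if they are isomorphic, and $\QI(\Gamma)=\Aut(\Gamma)$.
\end{enumerate}
\end{mainthm}

Here the rank is $|S|$. By Moussong's criterion \cite[Chapter 12]{Dav}, $W$ is word hyperbolic unless it has an irreducible affine standard parabolic subgroup of rank at least three, or two commuting infinite ones. The theorem thus applies to every indefinite type of rank two or three. It applies in any rank when $a_{st}a_{ts}\geq4$ for all $s\neq t$, a condition satisfied by almost all generalized Cartan matrices of a given size. The isomorphism problem left by part (3) is solved in \cite{CM}.

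The proof has three steps. In Section \ref{SecProduct} we show that a quasi-isometry of $\Gamma$ extends to a product of quasi-isometries of $X_+$ and $X_-$. This adapts the asymptotic cone method of \cite{KL} and \cite{KKL}, together with Eskin's idea that a random flat stays sublinearly close to the lattice. Section \ref{SecExact} contains the main new argument, a finiteness theorem for product maps one of whose components is an automorphism. As in the Zassenhaus lemma, we take commutators with a map close to the identity. The commutator with a suitable root element almost fixes a large part of $X_-$. This forces it to fix a large part of $X_+$, and hence to be trivial. In Section \ref{SecRigid} we remove the assumption on the components by means of the decomposition $\Gamma=B_+B_-B_+$. Commensuration then follows from finiteness, much as in \cite{Sch}.

We do not settle the problem for Weyl groups that are not word hyperbolic. The obstacle is described in Section \ref{SecFurther}.

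\section{Notation and preliminaries on twin buildings}

From now on $\Gamma$ and $\Gamma'$ are as in the Main Theorem, and $X'$, $\Omega'$, $o'$ denote the analogs for $\Gamma'$ of the objects below. Constants may depend on the two groups without mention. An $L$-quasi-isometry has multiplicative constant, additive constant and density constant at most $L$.

We regard $X_\pm$ as graphs of chambers, with Weyl distance $\delta$ and metric $d=\ell\circ\delta$. Each chamber has $q$ neighbors of each type $s\in S$. \emph{Automorphisms} are understood to preserve $\delta$. We give $X=X_+\times X_-$ the sum metric, and $W$ the metric $\ell(w^{-1}w')$. Since $W$ is word hyperbolic, the graphs $X_\pm$ are Gromov hyperbolic \cite[Chapters 12 and 18]{Dav}.

We use the following standard facts; see \cite[Chapters 5, 6 and 8]{AB} and \cite{Mar}. They are symmetric in the two signs, which are exchanged by the Chevalley involution of $\Gamma$.

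\begin{itemize}
\item[(T1)] Chambers $x,y$ of different signs have a codistance $\delta^*(x,y)=\delta^*(y,x)^{-1}\in W$. Let $w=\delta^*(x,y)$. If $\ell(ws)<\ell(w)$, then every $s$-neighbor $y'$ of $y$ has $\delta^*(x,y')=ws$. Otherwise exactly one of them has $\delta^*(x,y')=ws$, and the rest have $\delta^*(x,y')=w$.

\item[(T2)] The group $\Gamma$ preserves $\delta^*$. It acts transitively, with finite stabilizers, on the set $\Omega\subseteq X$ of \emph{opposite} pairs, those with $\delta^*=1$. Let $o=(c_+,c_-)$ be the base pair and $B_\pm$ the stabilizer of $c_\pm$. The standard twin apartment consists of the sets $\Sigma_\pm=\{wc_\pm : w\in W\}$, where
\[
 \delta(vc_\pm,wc_\pm)=\delta^*(vc_\pm,wc_\mp)=v^{-1}w .
\]
Any two chambers lie in one of its $\Gamma$-translates, and $\Sigma_+$ is the set of $x$ with $\delta(c_+,x)=\delta^*(c_-,x)$.

\item[(T3)] Identify a real root $\gamma$ with the convex set $\{w\in W: w^{-1}\gamma>0\}$. Its root group $U_\gamma$ fixes $wc_+$ for $w\in\gamma$, and $wc_-$ for $w\notin\gamma$. Its \emph{wall} is the union of the pairs $\{w,ws\}$ with $w\in\gamma$ and $ws\notin\gamma$. For such a pair, the $s$-panel of $wc_\pm$ equals $U_\gamma\{wc_\pm,wsc_\pm\}$.

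\item[(T4)] If $\alpha\subsetneq\gamma$ are real roots, then the integers $\langle\alpha,\gamma^\vee\rangle$ and $\langle\gamma,\alpha^\vee\rangle$ are positive. Moreover $U_\alpha$ commutes with $U_\gamma$ unless $\alpha+\gamma$ is a real root.

\item[(T5)] A nontrivial normal subgroup of $\Gamma$ is transitive on $X_+$ and on $X_-$.
\end{itemize}

The group $\Gamma$ is finitely generated, and by \cite[Theorem 1.1]{CR2} the orbit map $\Gamma\to X$ is a quasi-isometric embedding. We therefore replace $\Gamma$ by $\Omega$, with the metric induced from $X$. The \emph{depth} $h(x,y)=\ell(\delta^*(x,y))$ is the distance from $(x,y)$ to $\Omega$. By (T1), this distance can be realized by moving either coordinate alone.

\begin{lemma}\label{LemBasic}
\begin{enumerate}
\item[(a)] Any two chambers of the same sign have a common opposite. Consequently $\Gamma=B_+B_-B_+$.
\item[(b)] If $x$ is opposite to $y$ and $y'$, then there are three geodesic rays from $x$ consisting of chambers opposite to $y$ and $y'$, whose pairwise Gromov products at $x$ are uniformly bounded.
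\item[(c)] Two $L$-quasi-isometries $X_\pm\to X'_\pm$ at finite distance are at distance at most $C(L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Given $x,x'$, choose $y$ opposite to $x$ with $h(x',y)$ minimal. If $h(x',y)>0$, then for some $s$ all $s$-neighbors of $y$ have smaller depth with respect to $x'$. Since $q-1$ of them are opposite to $x$, this is a contradiction. Now let $\beta\in\Gamma$. A common opposite of $c_+$ and $\beta c_+$ has the form $b_1c_-$ with $b_1\in B_+$. Then $b_1^{-1}\beta c_+\in B_-c_+$, so $\beta\in B_+B_-B_+$.

(b) Follow galleries from $x$ whose type is a fixed infinite reduced word. At every step at least $q-2\geq2$ choices remain opposite to $y$ and $y'$. After $i$ steps we reach at least $2^i$ different chambers. For a suitable fixed $i$, three of these are far apart compared with the hyperbolicity constant, and we prolong the corresponding galleries.

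(c) By (b), each chamber is a coarse center of an ideal triangle. Apply the Morse lemma.
\end{proof}

A \emph{random gallery} of a given type is obtained by choosing at each step, uniformly and independently, one of the $q$ neighbors of the prescribed type.

\begin{lemma}\label{LemRandom}
There are $C>0$ and $\theta<1$ such that, for a random gallery $x_0,x_1,\ldots$ and a chamber $y$ of the other sign,
\[
 \mathbb P\bigl(h(x_i,y)\geq m\bigr)\leq Cq^{h(x_0,y)}\theta^m\qquad\text{for all } i \text{ and } m.
\]
\end{lemma}
\begin{proof}
By (T1), the sequence $\delta^*(y,x_i)$ is a Markov chain on $W$, and each of its steps preserves the measure $w\mapsto q^{-\ell(w)}$. Hence $\mathbb P(\delta^*(y,x_i)=w)\leq q^{h(x_0,y)-\ell(w)}$. The numbers $q^{-m}\#\{w:\ell(w)=m\}$ are submultiplicative and tend to zero by \eqref{Lattice}, so they decay exponentially.
\end{proof}

\begin{definition}
An \emph{$L$-map} $f:X\to X'$ is a product $f_+\times f_-$ of $L$-quasi-isometries $X_\pm\to X'_\pm$ such that $f(\Omega)$ is within Hausdorff distance $L$ of $\Omega'$. It is \emph{based} if $d(fo,o')\leq L$. Its \emph{class} $[f]$ is taken modulo finite distance. When $X'=X$, we call $f$ \emph{trivial} if it is in the class of the identity.
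\end{definition}

Composites and quasi-inverses of $L$-maps are $L'$-maps, with $L'$ depending only on $L$. Composing with elements of $\Gamma$ or $\Gamma'$ does not change $L$, and every $L$-map becomes based after composing with an element of $\Gamma'$. By local finiteness, a sequence of based $L$-maps has a subsequence converging pointwise to a based $L$-map.

The classes of all $L$-maps $X\to X$, for varying $L$, form a group $\cQ$. The homomorphism $\Gamma\to\cQ$ is injective. Indeed, its kernel has bounded orbits by Lemma \ref{LemBasic}(c), and so is trivial by (T5).

\section{Quasi-isometries and the product structure}\label{SecProduct}

In this section we extend quasi-isometries of the lattice to the ambient product.

\begin{theorem}\label{ThmProduct}
For every $L$ there is $L'$ such that every $L$-quasi-isometry $\phi:\Omega\to\Omega'$ is, after possibly exchanging the factors of $X'$, within distance $L'$ of the restriction of an $L'$-map.
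\end{theorem}

We first prove two topological lemmas. The first is a case of a result in \cite[Section 6]{KL}.

\begin{lemma}\label{LemDisc}
Let $D$ be a closed disc embedded in a product $T_1\times T_2$ of $\R$-trees. Every compact set $P\subseteq D\setminus\partial D$ lies in a product of two finite subtrees.
\end{lemma}
\begin{proof}
Replace $T_i$ by the projection of $D$. Then $T_1\times T_2$ is compact and contractible, of covering dimension at most two. Choose a product $K$ of finite subtrees so that the nearest point retraction $r$ onto $K$ moves points by less than $d(P,\partial D)$. The track $H$ of the geodesic homotopy from $\partial D$ to $r(\partial D)$ misses $P$.

Suppose $p\in P\setminus K$, and take an open disc $O\subseteq D$ about $p$ that misses $H\cup K$. Collapsing the complement of $O$ gives a map $D\cup H\cup K\to S^2$. By the dimension bound it extends to $T_1\times T_2$ \cite[Theorem VI.4]{HW}, so it is null-homotopic. But it has degree $\pm1$ on the singular sphere formed by $D$, the homotopy and $r|_D$.
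\end{proof}

\begin{lemma}\label{LemRect}
Let $E$ be a subset of a product of two $\R$-trees that contains a product $I\times J$ of nondegenerate arcs. Assume that for each interior point $a$ of $I$ there is a nondegenerate arc $I_a$ starting at $a$, with $I_a\cap I=\{a\}$ and $I_a\times J\subseteq E$. Assume the same with the factors exchanged. If $\iota:E\to T_1\times T_2$ is a continuous injection into a product of $\R$-trees, then one of its two coordinates is constant on every segment $I\times\{b\}$.
\end{lemma}
\begin{proof}
Let $p=(a,b)$ be an interior point of $I\times J$. The space $(I\cup I_a)\times J$ is a union of three discs, each with $p$ in its interior. By Lemma \ref{LemDisc}, a neighborhood of $p$ in this space is mapped into a product of finite trees. Interior points of $\{a\}\times J$ have no planar neighborhood, so near $p$ this segment is mapped into the $1$-skeleton. The same holds for $I\times\{b\}$. Thus each of the four horizontal or vertical half-segments from $p$ has an initial piece on which one coordinate of $\iota$ is constant.

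Take closed rectangles $R$ and $R_1$, with $R$ in the interior of $R_1$ and $R_1$ in the interior of $I\times J$. Then $\iota(R_1)$ lies in a product $K$ of finite trees. Subdivide $K$ so that no closed square meets both $\iota(R)$ and $\iota(\partial R_1)$. By invariance of domain, an open square $\sigma$ meeting $\iota(R)$ is contained in $\iota(R_1)$. So $\iota$ restricts to a homeomorphism from a planar domain $O_\sigma$ onto $\sigma$.

At a point of $O_\sigma$, the four half-segments are mapped to the four axis directions in $\sigma$, respecting the cyclic order up to reversal. Hence horizontal and vertical segments in $O_\sigma$ go to straight axis-parallel segments, and crossing ones go to perpendicular ones. It follows that $\iota^{-1}|_\sigma$ is locally, and therefore globally, a product map, up to exchanging the factors. In particular $O_\sigma$ is a rectangle.

The closures of the finitely many $O_\sigma$ cover $R$, since the $1$-skeleton of $K$ contains no disc. If two of them share a nondegenerate segment, then $\iota$ exchanges the factors on both or on neither. Since $R$ minus a finite set is connected, the same alternative holds on all of $R$. Now let $R$ exhaust $I\times J$.
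\end{proof}

Extend $\phi=(\phi_+,\phi_-)$ to $X$ by first moving each point to a nearest point of $\Omega$.

\begin{lemma}\label{LemSegment}
For all $L,R,\epsilon>0$ there is $r_0$ with the following property. Let $\phi$ be as in Theorem \ref{ThmProduct}, let $\sigma\subseteq X_+$ be a geodesic of length $r\geq r_0$, and suppose $h\leq R$ on $\sigma\times\{y\}$. Then one of the sets $\phi_\pm(\sigma\times\{y\})$ has diameter at most $\epsilon r$.
\end{lemma}
\begin{proof}
Suppose $\phi_n,\sigma_n,y_n$ are counterexamples with $r_n\to\infty$. Rescale by $1/r_n$ and take ultralimits, based at a point of $\sigma_n\times\{y_n\}$ and at its image. The four buildings converge to $\R$-trees. The limit $E$ of $\Omega$ contains the limit of any sequence of depth $o(r_n)$. The $\phi_n$ induce a bi-Lipschitz embedding $\iota$ of $E$ in a product of two $\R$-trees. Let $I$ be the limit of $\sigma_n$.

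We need a way to produce arcs. Let $x_n$ be a chamber, $P_n$ a set of chambers of the same sign, and $Q_n$ a set of chambers of the other sign. Suppose that $|P_n|,|Q_n|\leq r_n+1$ and that $h=O(\log r_n)$ on $\{x_n\}\times Q_n$. Let $\tau$ be a random gallery from $x_n$ of reduced type and length $r_n$. By Lemma \ref{LemRandom} and a union bound, $h=O(\log r_n)$ on $\tau\times Q_n$ with probability tending to one. Next choose $\eta>0$ such that balls of radius $\eta i$ contain at most $q^{i/2}$ chambers. Since $\tau(i)$ is uniformly distributed on $q^i$ chambers,
\[
 \mathbb P\bigl(d(\tau(i),P_n)\leq\eta i\text{ for some }i\geq\sqrt{r_n}\bigr)
 \leq (r_n+1)\sum_{i\geq\sqrt{r_n}}q^{-i/2}\longrightarrow0 .
\]
So there is an arc of length one from $\lim x_n$ that meets $\lim P_n$ at most at its origin, and whose product with $\lim Q_n$ lies in $E$.

Apply this at $y_n$ with $Q_n=\sigma_n$. We get geodesics $\tau_n$ whose limit $J$ satisfies $I\times J\subseteq E$. Then apply it at points of $\sigma_n$ with $(P_n,Q_n)=(\sigma_n,\tau_n)$, and at points of $\tau_n$ with $(P_n,Q_n)=(\tau_n,\sigma_n)$. This verifies the hypotheses of Lemma \ref{LemRect}. Hence one coordinate of $\iota$ is constant on $I\times\{\lim y_n\}$, a contradiction.
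\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmProduct}]
Call a geodesic ray or line $\xi\subseteq X_+$ \emph{shallow} if $h$ is bounded on $\xi\times\{y\}$ for one, hence for every, $y\in X_-$. Let $R$ be such a bound. Apply Lemma \ref{LemSegment} with $\epsilon=1/(4L)$ and a large $r=r(L,R)$. On each subsegment of length $r$, one coordinate of $\phi(\cdot,y)$ has diameter at most $r/(4L)$, and the other has diameter at least $3r/(4L)-O(1)$. Shifting the subsegment by one step changes these diameters by $O(1)$. So there is a sign $e$ such that
\[
 d\bigl(\phi_{-e}(\xi(i),y),\phi_{-e}(\xi(j),y)\bigr)\leq\frac{|i-j|+r}{4L}\qquad\text{for all }i,j.
\]
Therefore $\phi_e(\xi(\cdot),y)$ is a quasi-geodesic, with constants depending only on $L$ and $R$.

For a ray, $\phi_e$ is the only coordinate with asymptotic speed greater than $1/(2L)$. Thus $e$ depends only on the endpoint of the ray, and not on $y$. A line joining the endpoints of two shallow rays is shallow. So all shallow rays and lines in $X_+$ have the same sign $e_+$. In the same way $X_-$ has a sign $e_-$.

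Let $x\in X_+$ be opposite to $y$ and $y'$. Join the endpoints of the rays of Lemma \ref{LemBasic}(b) by three lines. These pass uniformly close to $x$ and have uniformly bounded depth with respect to both $y$ and $y'$. Their images under $\phi_{e_+}(\cdot,y)$ and $\phi_{e_+}(\cdot,y')$ are two uniformly quasi-geodesic ideal triangles with the same vertices. By the Morse lemma,
\begin{equation}\label{EqFiber}
 d\bigl(\phi_{e_+}(x,y),\phi_{e_+}(x,y')\bigr)\leq C(L).
\end{equation}
In particular $\phi_{e_+}(x,\cdot)$ is bounded on rays opposite to $x$, so $e_-\neq e_+$. After exchanging the factors of $X'$ if necessary, $e_\pm=\pm$.

Put $f_+(x)=\phi_+(x,y)$ for some $y$ opposite to $x$, and define $f_-$ symmetrically. By \eqref{EqFiber}, $f_+\times f_-$ is uniformly close to $\phi$ on $\Omega$. The maps $f_\pm$ are coarsely Lipschitz, because adjacent chambers have a common opposite. The same construction applied to a quasi-inverse of $\phi$ gives their quasi-inverses.
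\end{proof}

\section{Finiteness when one component is an automorphism}\label{SecExact}

In this section $X'=X$. We call an $L$-map $k$ \emph{exact} if $k_+$ is an automorphism of $X_+$.

\begin{theorem}\label{ThmExact}
For every $L$ there is $N$ such that every based exact $L$-map $k$, with $k_+$ fixing the ball $B(c_+,N)$ pointwise, is trivial.
\end{theorem}

The proof occupies the next two subsections. We record first the form in which the theorem will be used. Let $\cC$ be the commensurator of $\Gamma$ in $\cQ$.

\begin{corollary}\label{CorExact}
The based $L$-maps $k$ such that $k_+$ or $k_-$ is an automorphism fall into finitely many classes. These classes lie in $\cC$.
\end{corollary}
\begin{proof}
By symmetry it suffices to treat exact maps. There are finitely many possible restrictions of $k_+$ to a given ball. If two maps have the same restriction to a large enough ball, Theorem \ref{ThmExact} applies to the composite of one with a quasi-inverse of the other. This proves finiteness. For $\gamma\in\Gamma$, some $\gamma'k\gamma$ with $\gamma'\in\Gamma$ is a based exact $L$-map. So $[k]\Gamma$ meets only finitely many cosets in $\Gamma\backslash\cQ$. The same holds for $[k]^{-1}$, whence $[k]\in\cC$.
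\end{proof}

\subsection{Three rigidity lemmas}

An $L$-map controls the length of the codistance only up to a multiplicative error. For exact maps much more is true.

\begin{lemma}\label{LemWeyl}
If $k$ is an exact $L$-map, then $d\bigl(\delta^*(x,y),\delta^*(k_+x,k_-y)\bigr)\leq L$ for all $(x,y)\in X$.
\end{lemma}
\begin{proof}
Call the two codistances $w$ and $w'$. In a twin apartment containing $k_+x$ and $k_-y$, take the chamber $k_+x_1$ with $\delta(k_+x,k_+x_1)=w$. Then $\delta^*(k_+x_1,k_-y)=w^{-1}w'$. On the other hand $\delta(x,x_1)=w$, so $x_1$ is opposite to $y$ by (T1). Hence $\ell(w^{-1}w')\leq L$.
\end{proof}

\begin{lemma}\label{LemApartment}
For every $L$ there is $N$ such that, if $k$ is a based exact $L$-map and $k_+$ fixes $B(c_+,N)$ pointwise, then $k_+$ fixes $\Sigma_+$ pointwise.
\end{lemma}
\begin{proof}
Write $\delta^*(c_-,k_+wc_+)=\kappa(w)w$. Since $d(k_-c_-,c_-)\leq L$, Lemma \ref{LemWeyl} gives $\ell(\kappa(w))\leq2L$. The chambers $k_+wc_+$ and $k_+wsc_+$ are $s$-adjacent, so (T1) gives
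\[
 \kappa(w)^{-1}\kappa(ws)\in\{1,\,wsw^{-1}\}.
\]
Thus $\kappa$ can change only across the finitely many walls whose reflections have length at most $4L$. These cut $W$ into finitely many convex sets, on each of which $\kappa$ is constant. Choose $N$ so that all these sets meet $B(1,N)$. Then $\kappa$ is identically $1$. So $\delta^*(c_-,k_+wc_+)=w=\delta(c_+,k_+wc_+)$, and $k_+wc_+=wc_+$ by (T2).
\end{proof}

\begin{lemma}\label{LemIdentity}
Let $k$ be an $L$-map.
\begin{enumerate}
\item[(a)] If one component of $k$ has bounded displacement, then $k$ is trivial.
\item[(b)] Suppose that, for each $y\in X_-$, the map $k_+$ fixes pointwise arbitrarily large balls centered at chambers opposite to $y$. Then $k_-$ has displacement at most $L$, and $k$ is trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $y\in X_-$ and put $y'=k_-y$. A twin apartment containing $y$ and $y'$ contains a chamber $x_1$ opposite to $y$ with $h(x_1,y')=d(y,y')$. Hence $d(y,y')\leq L+d(x_1,k_+x_1)$. This and the symmetric statement prove (a).

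For (b), the stabilizer $\Lambda\leq\Gamma$ of both $y$ and $y'$ has finite index in the stabilizer of $y$, which is transitive on the chambers opposite to $y$. So all those chambers lie within a fixed distance of $\Lambda x_1$. By hypothesis $k_+$ then fixes some $x\in\Lambda x_1$, and $d(y,y')=h(x,y')=h(k(x,y))\leq L$.
\end{proof}

\subsection{Commutators with root elements}

We need a root group that commutes with all root groups lying far out in some direction.

\begin{lemma}\label{LemRoot}
There are a positive real root $\alpha$, a set $D\subseteq W\setminus\alpha$ and a geodesic ray $(w_i)$ from $1$ in $W$ such that:
\begin{enumerate}
\item[(a)] $d(w_i,W\setminus D)\to\infty$;
\item[(b)] $U_\alpha$ commutes with $U_\gamma$ for every positive real root $\gamma$ whose wall meets $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
The centralizer of a reflection acts on its wall with finitely many orbits. Centralizers in hyperbolic groups are quasi-convex, and there are finitely many $W$-orbits of walls. So the walls are uniformly quasi-convex. These centralizers have infinite index, since $W$ is infinite and irreducible. Hence their limit sets are nowhere dense in $\partial W$ (in rank two they are empty). By Baire's theorem there is $\xi\in\partial W$ in the limit set of no wall. Let $\Psi$ be the set of real roots disjoint from a neighborhood of $\xi$. It contains exactly one of each pair $\pm\gamma$.

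We claim:
\begin{equation}\label{EqSep}
\text{for $\beta\in\Psi$, every wall meeting a small enough neighborhood of $\xi$ misses $\beta$.}
\end{equation}
Otherwise some walls contain points $p_n\to\xi$ and points $p_n'\in\beta$. The geodesics $[p_n,p_n']$ meet a fixed ball. By quasi-convexity the walls meet a larger fixed ball, so there are finitely many of them. One of them accumulates at $\xi$, contrary to its choice.

If $|S|=2$, then $A$ is symmetrizable, and we let $\alpha\in\Psi$ be a real root of maximal length.

If $|S|\geq3$, we claim that there are $\alpha',\alpha''\in\Psi$ with $\langle\alpha',\alpha''^\vee\rangle=-m<0$. Suppose not. For $w\in W$, color $s\in S$ according to whether $w\alpha_s\in\Psi$, where $\alpha_s$ is the simple root. This is a proper $2$-coloring of the connected Dynkin diagram. Passing from $w$ to $ws$ changes the color of $s$, hence of every vertex. But it preserves the color of any other vertex not adjacent to $s$. So the diagram is complete and $2$-colorable, contradicting $|S|\geq3$. We let $\alpha=\alpha'+m\alpha''$. This is the reflection of $\alpha'$ in $\alpha''$, so it is a real root, and it lies in $\Psi$.

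In either case, translate everything by an element of $W$ so that $1\in\alpha$. Let $(w_i)$ be a ray from $1$ to $\xi$, and let $D$ be the part of $W$ in a small neighborhood of $\xi$. Then (a) holds. By \eqref{EqSep}, every $\gamma$ as in (b) strictly contains $\alpha$. Suppose (b) fails for all such $D$. By (T4) there are distinct real roots $\gamma_n\supsetneq\alpha$ such that $\mu_n=\alpha+\gamma_n$ is a real root, and points $p_n\notin\gamma_n$ on their walls with $p_n\to\xi$.

If $|S|=2$, then $\mu_n$ is longer than $\alpha$ by (T4), which is impossible. If $|S|\geq3$, note that $\alpha\subsetneq\mu_n\subsetneq\gamma_n$. So the wall of $\mu_n$ meets $[1,p_n]$. As the $\mu_n$ are distinct, their walls leave every ball, and the meeting points tend to $\xi$. For large $n$ the root $\mu_n$ therefore meets $\alpha'$ and $\alpha''$, and strictly contains them by \eqref{EqSep}. Now (T4) yields the contradiction
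\[
 2=\langle\mu_n,\mu_n^\vee\rangle
 =\langle\alpha',\mu_n^\vee\rangle+m\langle\alpha'',\mu_n^\vee\rangle+\langle\gamma_n,\mu_n^\vee\rangle\geq3 .\qedhere
\]
\end{proof}

Consider the maps $\rho_+=\delta(c_+,\cdot)$ on $X_+$ and $\rho_-=\delta^*(c_+,\cdot)$ on $X_-$. They are $1$-Lipschitz and $B_+$-invariant. For $F\subseteq W$, let $V_F\leq B_+$ be generated by the $U_\gamma$ such that $\gamma$ is positive and its wall meets $F$. The description of panels in (T3) shows:
\begin{equation}\label{EqComp}
\text{$V_F\cdot Fc_\pm$ is a union of connected components of $\rho_\pm^{-1}(F)$.}
\end{equation}

\begin{lemma}\label{LemCommute}
Let $\alpha$ be as in Lemma \ref{LemRoot} and let $u\in U_\alpha$. Let $k_n$ be exact $L$-maps such that, for every $(x,y)\in X$,
\begin{equation}\label{EqNull}
 k_{n,+}x=x\quad\text{and}\quad d(k_{n,-}y,y)\leq L\qquad\text{for all large }n.
\end{equation}
Then $[k_n]$ commutes with $u$ for all large $n$.
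\end{lemma}
\begin{proof}
Take $D$ and $(w_i)$ from Lemma \ref{LemRoot}. The element $u$ centralizes $V_D$ and fixes $Dc_-$ pointwise, so it fixes $Y=V_D\cdot Dc_-$ pointwise.

Let $F$ be the component of $\{w:d(w,W\setminus D)>3L+1\}$ containing a tail of the ray. Then $d(w_i,W\setminus F)\to\infty$. Let $F_1$ be the $1$-neighborhood of $F$, put $Y_1=V_F\cdot F_1c_-\subseteq Y$, and fix $y_0\in Y_1$. The set $Y_1$ is connected, since each generator of $V_F$ fixes a chamber of the connected set $F_1c_-$.

Write $k=k_n$ with $n$ large. Then $k_+c_+=c_+$, so by Lemma \ref{LemWeyl} the map $k_-$ changes $\rho_-$ by at most $L$. It also moves $y_0$ by at most $L$, and takes adjacent chambers to chambers at distance at most $2L$. Thus $k_-(Y_1)$ and $y_0$ lie in a connected set on which $\rho_-$ stays within $3L$ of $F_1$, hence in $D$. By \eqref{EqComp}, $k_-(Y_1)\subseteq Y$.

Let $\bar k$ be a quasi-inverse of $k$ with $\bar k_+=k_+^{-1}$, and put $g=\bar k u^{-1}ku$. This is an exact $L_1$-map, and $g_-$ moves the points of $Y_1$ by at most $L_1$, where $L_1$ is independent of $n$. As $u\in B_+$, the automorphism $g_+$ fixes pointwise a ball about $c_+$ whose radius tends to infinity with $n$. For each $v\in V_F$, the conjugate $v^{-1}gv$ fixes the same ball and moves $y_0$ by at most $L_1$. So it is a based exact $L_2$-map, with $L_2$ independent of $n$ and $v$. By Lemma \ref{LemApartment}, for large $n$ the automorphism $g_+$ fixes $V_F\cdot\Sigma_+$ pointwise. In particular it fixes $Z=V_F\cdot Fc_+$ pointwise.

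It remains to check the hypothesis of Lemma \ref{LemIdentity}(b) for $g$. Fix $y\in X_-$, and choose $i_0$ with $w_i\in F$ for $i\geq i_0$. Let $(x_i)_{i\geq i_0}$ be a random gallery from $w_{i_0}c_+$ having the same type as the tail of the ray. Then $\rho_+(x_i)=w_i$. By \eqref{EqComp}, the gallery stays in $Z$, and $Z$ contains the ball of radius $d(w_i,W\setminus F)-1$ about $x_i$. By Lemma \ref{LemRandom}, there is $m$ independent of $i$ such that $h(x_i,y)\leq m$ with positive probability. So $Z$ contains arbitrarily large balls centered at chambers opposite to $y$, and $g$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmExact}]
Suppose that $k_n$ are nontrivial based exact $L$-maps with $k_{n,+}$ fixing $B(c_+,n)$ pointwise. Pass to a pointwise convergent subsequence. Lemma \ref{LemIdentity}(b), applied to the limit, shows that \eqref{EqNull} holds. This condition is preserved under conjugation by a fixed element of $\Gamma$.

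Choose $u\neq1$ in $U_\alpha$. By (T5) its conjugates generate a group transitive on $X_+$. As $X_+$ is connected and locally finite, finitely many conjugates already generate a transitive group $H$. By Lemma \ref{LemCommute}, $[k_n]$ centralizes $H$ for large $n$. Lemma \ref{LemBasic}(c) then bounds the distance between $k_{n,+}\eta c_+$ and $\eta k_{n,+}c_+=\eta c_+$, uniformly in $\eta\in H$. So $k_{n,+}$ has bounded displacement, and $k_n$ is trivial by Lemma \ref{LemIdentity}(a). This is a contradiction.
\end{proof}

\section{Finiteness and rigidity for arbitrary quasi-isometries}\label{SecRigid}

We now drop the assumption that a component is an automorphism.

\begin{theorem}\label{ThmFinite}
For each $L$, the based $L$-maps $X\to X'$ fall into finitely many classes.
\end{theorem}

The group $B_+$ has bounded orbits in $X_+$. Moving the base point by elements of $B_+$ therefore changes the first component of a limit map only by an automorphism. The next lemma makes this precise.

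\begin{lemma}\label{LemStep}
For every $L$ and every finite set $\cS\subseteq\cC$ there is a finite set $\cS'\subseteq\cC$ with the following property. Let $g_n:X\to X$ be $L$-maps converging pointwise to $k$, with $[k]\in\cS$. Let $(b_n)$ be a sequence in $B_+$ or a sequence in $B_-$, and let $\gamma_n\in\Gamma$. If the maps $\gamma_ng_nb_n$ are based and converge pointwise to $k'$, then $[k']\in\cS'$.
\end{lemma}
\begin{proof}
Suppose $b_n\in B_+$, the other case being symmetric. Since $\cS\subseteq\cC$, there are finitely many maps $m_j$ with $[m_j]\in\cC$ and $\cS\Gamma\subseteq\bigcup_j\Gamma[m_j]$. Along a subsequence, $[kb_n]=\lambda_n[m_j]$ with $\lambda_n\in\Gamma$ and $j$ fixed. By Lemma \ref{LemBasic}(c), the maps $kb_n$ and $\lambda_nm_j$ are within distance $C=C(L,\cS)$.

For $x\in X_+$, the chambers $b_nx$ stay in a finite set. So for large $n$ we have $k'_+x=\gamma_nk_+b_nx$, which is within $C$ of $\gamma_n\lambda_nm_{j,+}x$. Hence a subsequence of $\gamma_n\lambda_n$ converges on $X_+$ to an automorphism $a$, and $k'_+$ is within $C$ of $am_{j,+}$. The class $[k'][m_j]^{-1}$ thus contains a based $L_1$-map with first component $a$, where $L_1=L_1(L,\cS)$. Apply Corollary \ref{CorExact}.
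\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmFinite}]
Suppose there are infinitely many classes. Choose a pointwise convergent sequence of maps in distinct classes, and compose it with a quasi-inverse of its limit. After enlarging $L$, we obtain nontrivial $L$-maps $g_n:X\to X$ converging pointwise to a trivial one. Let $C_0$ bound the displacement of trivial $L$-maps, as in Lemma \ref{LemBasic}(c).

For a radius $R$, let $\Delta_n(z)$ be the maximal displacement of $g_n$ on the ball $B(z,R)\subseteq X$. Since $\Gamma$ is finitely generated, any two points of $\Omega$ are joined by a chain in $\Omega$ with steps of bounded length. Along one step $\Delta_n$ changes by at most some constant $C_1-C_0$, independent of $n$ and $R$.

Apply Lemma \ref{LemStep} three times, with the constant $\max(L,C_1)$ and starting from $\cS_0=\{1\}$, to get finite sets $\cS_1,\cS_2,\cS_3$. By Lemma \ref{LemBasic}(c), we can choose $R$ so large that no $L$-map in a nontrivial class of $\cS_3$ has displacement at most $C_1$ on $B(o,R)$.

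For large $n$ we have $\Delta_n(o)\leq C_0$. On the other hand $\Delta_n$ is unbounded on $\Omega$, because $g_n$ is nontrivial and $\Omega$ projects onto both factors. So there are $\beta_n\in\Gamma$ with $C_0<\Delta_n(\beta_no)\leq C_1$. A subsequence of $\beta_n^{-1}g_n\beta_n$ converges to an $L$-map $k$ whose maximal displacement on $B(o,R)$ lies in $(C_0,C_1]$. In particular $k$ is nontrivial.

By Lemma \ref{LemBasic}(a), write $\beta_n=b_{n,1}b_{n,2}b_{n,3}\in B_+B_-B_+$. Multiply $g_n$ on the right by these three factors in turn. Each time, multiply on the left by elements of $\Gamma$ to make the maps based, and pass to a convergent subsequence. At the last step choose the left factors so as to arrive at $\beta_n^{-1}g_n\beta_n$. Lemma \ref{LemStep} gives $[k]\in\cS_3$, contradicting the choice of $R$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
(1) After composing with the Chevalley involution of $\Gamma'$ if necessary, Theorem \ref{ThmProduct} lets us represent the quasi-isometry by an $L$-map $f$. By Theorem \ref{ThmFinite}, the set $\Gamma'\backslash\Gamma'[f]\Gamma$ is finite. So the stabilizer $\Gamma_0\leq\Gamma$ of $\Gamma'[f]$ has finite index. For $\gamma\in\Gamma_0$ we have $[f]\gamma=\vartheta(\gamma)[f]$, and this defines an injective homomorphism $\vartheta:\Gamma_0\to\Gamma'$. By Lemma \ref{LemBasic}(c), $f(\gamma o)$ is uniformly close to $\vartheta(\gamma)f(o)$. Thus $f$ is at finite distance from $\vartheta$. The image of $\vartheta$ is coarsely dense, so it has finite index.

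In particular the abstract commensurator of $\Gamma$ surjects onto $\QI(\Gamma)$. It also injects, because $\Gamma$ embeds in $\QI(\Gamma)$ and a commensuration acts by conjugation by its image.

(2) Let $H$ be finitely generated and quasi-isometric to $\Omega$. Its left translations induce quasi-isometries of $\Omega$ with uniform constants, and hence a homomorphism $\pi:H\to\QI(\Gamma)$. By Theorem \ref{ThmProduct}, a subgroup of index at most two acts through $L$-maps, for a single $L$. This quasi-action is proper and cobounded. Lemma \ref{LemBasic}(c) and properness show that $\ker\pi$ is finite. By Theorem \ref{ThmFinite}, $\pi(H)$ meets only finitely many cosets of $\Gamma$, so $\pi(H)\cap\Gamma$ has finite index in $\pi(H)$. Lemma \ref{LemBasic}(c) and coboundedness now show that this intersection has a coarsely dense orbit in $\Omega$. So it has finite index in $\Gamma$ too.

(3) In rank at least three, an infinite irreducible word hyperbolic Coxeter group is not affine. For infinite irreducible non-affine $W$ and $q\geq4$, the lattice $\Gamma(A,q)$ has no proper subgroup of finite index \cite{CR1}. The assertion follows from (1).
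\end{proof}

\section{Further questions and remarks}\label{SecFurther}

\begin{question}
Does the Main Theorem hold for every indecomposable matrix of indefinite type?
\end{question}

The main obstacle is Theorem \ref{ThmProduct}. Lemma \ref{LemDisc} uses the fact that the asymptotic cones of $X$ have dimension two, and this fails once $W$ contains $\mathbb Z^2$. In Sections \ref{SecExact} and \ref{SecRigid}, hyperbolicity enters the proof of Theorem \ref{ThmFinite} only through Lemmas \ref{LemBasic}(c) and \ref{LemRoot}.

\begin{remark}
Apart from part (3) of the Main Theorem, we used the hypothesis $q\geq4$ only to construct the rays in Lemma \ref{LemBasic}(b). We have not treated the fields $\F_2$ and $\F_3$.
\end{remark}

\begin{question}
Is $\Gamma(A,q)$ still quasi-isometrically rigid when \eqref{Lattice} fails? Our only use of this condition in parts (1) and (2), beyond the cited results, is Lemma \ref{LemRandom}.
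\end{question}

\begin{thebibliography}{KKL}
\bibitem[AB]{AB} P.~Abramenko and K.~S.~Brown, \emph{Buildings: theory and applications}, Graduate Texts in Mathematics 248, Springer, 2008.
\bibitem[BP]{BP} M.~Bourdon and H.~Pajot, \emph{Rigidity of quasi-isometries for some hyperbolic buildings}, Comment. Math. Helv. \textbf{75} (2000).
\bibitem[CM]{CM} P.-E.~Caprace and B.~M\"uhlherr, \emph{Isomorphisms of Kac--Moody groups which preserve bounded subgroups}, Adv. Math. \textbf{206} (2006).
\bibitem[CR1]{CR1} P.-E.~Caprace and B.~R\'emy, \emph{Simplicity and superrigidity of twin building lattices}, Invent. Math. \textbf{176} (2009).
\bibitem[CR2]{CR2} P.-E.~Caprace and B.~R\'emy, \emph{Non-distortion of twin building lattices}, Geom. Dedicata \textbf{147} (2010).
\bibitem[CG]{CG} L.~Carbone and H.~Garland, \emph{Lattices in Kac--Moody groups}, Math. Res. Lett. \textbf{6} (1999).
\bibitem[Dav]{Dav} M.~W.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.
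\bibitem[Dru]{Dru} C.~Dru\c{t}u, \emph{Quasi-isometric classification of non-uniform lattices in semisimple groups of higher rank}, Geom. Funct. Anal. \textbf{10} (2000).
\bibitem[Esk]{Esk} A.~Eskin, \emph{Quasi-isometric rigidity of nonuniform lattices in higher rank symmetric spaces}, J. Amer. Math. Soc. \textbf{11} (1998).
\bibitem[HW]{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension theory}, Princeton University Press, 1941.
\bibitem[KKL]{KKL} M.~Kapovich, B.~Kleiner and B.~Leeb, \emph{Quasi-isometries and the de Rham decomposition}, Topology \textbf{37} (1998).
\bibitem[KL]{KL} B.~Kleiner and B.~Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES \textbf{86} (1997).
\bibitem[Mar]{Mar} T.~Marquis, \emph{An introduction to Kac--Moody groups over fields}, European Mathematical Society, 2018.
\bibitem[R\'em]{Rem} B.~R\'emy, \emph{Construction de r\'eseaux en th\'eorie de Kac--Moody}, C. R. Acad. Sci. Paris S\'er. I \textbf{329} (1999).
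\bibitem[Sch]{Sch} R.~E.~Schwartz, \emph{The quasi-isometry classification of rank one lattices}, Publ. Math. IH\'ES \textbf{82} (1995).
\bibitem[Tab]{Tab} J.~Taback, \emph{Quasi-isometric rigidity for $PSL_2(\mathbb Z[1/p])$}, Duke Math. J. \textbf{101} (2000).
\bibitem[Tits]{Tits} J.~Tits, \emph{Uniqueness and presentation of Kac--Moody groups over fields}, J. Algebra \textbf{105} (1987).
\bibitem[Wor]{Wor} K.~Wortman, \emph{Quasi-isometric rigidity of higher rank $S$-arithmetic lattices}, Geom. Topol. \textbf{11} (2007).
\bibitem[Xie]{Xie} X.~Xie, \emph{Quasi-isometric rigidity of Fuchsian buildings}, Topology \textbf{45} (2006).
\end{thebibliography}

\end{document}
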